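\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Higher uniformity of multiplicative functions at every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a bounded multiplicative function with large Gowers norm on a positive proportion of the intervals of length $H$ near $X$ must pretend to be $\chi(n)n^{it}$, as soon as $H$ exceeds a constant. This proves the local uniformity conjecture for all strongly aperiodic functions, all orders and all scales $X$, without logarithmic averaging. The main step is a comparison of short and long intervals that holds for every bounded multiplicative function.
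\end{abstract}

\maketitle

\section{Introduction}

Throughout, $f:\mathbb N\to\mathbb C$ is multiplicative and $|f|\le1$. We write $e(t)=e^{2\pi it}$, and $\E$, $\E^{\log}$ for ordinary and logarithmic averages. Put
$$M(f;X,Q)=\inf_{|t|\le X}\ \inf_{\chi\ (\mathrm{mod}\ q),\ q\le Q}\Big(\sum_{p\le X}\frac{1-\mathrm{Re}\,f(p)\overline{\chi(p)}p^{-it}}{p}\Big)^{1/2}.$$
The function $f$ is \emph{strongly aperiodic} if $M(f;X,Q)\to\infty$ as $X\to\infty$ for every $Q$. The M\"obius function $\mu$ and the Liouville function $\lambda$ are examples. With the normalized Gowers norms on intervals, let
$$\mathcal U_s(f;X,H)=\frac1X\int_X^{2X}\|f\|_{U^{s+1}[x,x+H]}\,dx .$$

\medskip
\noindent{\bf Local Uniformity Conjecture:} {\em If $f$ is strongly aperiodic, then $\mathcal U_s(f;X,H)\to0$ whenever $H\to\infty$ and $X\ge H^2$.}
\medskip

The case $s=0$ is due to Matom\"aki, Radziwi\l\l\ and Tao \cite{MR,MRT}. Tao \cite{Tao2} showed that the logarithmically averaged conjecture for $\lambda$ is equivalent to the logarithmic Chowla and Sarnak conjectures. For $H\ge X^\theta$ the conjecture was proved in \cite{MRT2} when $s=1$, and by Matom\"aki, Radziwi\l\l, Tao, Ter\"av\"ainen and Ziegler \cite{MRTTZ} for all $s$. For $s=1$, Walsh \cite{W1} reached $H\ge\exp((\log X)^{1/2+\epsilon})$ and Pilatte \cite{P} reached $H\ge\exp((\log X)^{2/5+\epsilon})$. Under GRH, Walsh \cite{W2} reached $H\ge(\log X)^{\psi(X)}$ for any $\psi\to\infty$. For arbitrarily slowly growing $H$, the Fourier case was known with the frequencies restricted to small sets \cite{Mc,HXY,KLRT}.

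Our main result is an inverse theorem, uniform in $f$, in which $H$ only has to exceed a constant.

\begin{thm}\label{main}
For every $s\ge1$ and $\delta>0$ there is $C$ with the following property. If $C\le H\le X^{1/2}$ and $\mathcal U_s(f;X,H)\ge\delta$, then
$$M\big(f;C(X/H)^{s+1},C\big)\le C .$$
\end{thm}

The functions $\chi(n)n^{it}$ with $|t|\le(X/H)^{s+1}$ show that the range of $t$ has the right size.

We deduce Theorem \ref{main} from a comparison of scales which needs no hypothesis on $f$. Fix a filtered nilmanifold $G/\Gamma$ of degree $s$, with $G$ connected and simply connected, and a Lipschitz function $F$ on it with $|F|\le1$. Let $\Poly(G)$ be the group of polynomial sequences adapted to the filtration. For a positive integer $T$, cut $(Y,eY]$ into the \emph{cells} $I_i(Y)=(Ye^{i/T},Ye^{(i+1)/T}]$, $0\le i<T$, and put
$$\rho_T(Y)=\sum_{i=0}^{T-1}\ \sup_{g\in\Poly(G)}\Big|\sum_{n\in I_i(Y)}\frac{f(n)\overline{F(g(n)\Gamma)}}{n}\Big| .$$
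Thus $\rho_T(HT)$ measures correlation with nilsequences on intervals of length about $H$.

\begin{thm}\label{comp}
Let $L$ be sufficiently large and $\exp\exp(100L)\le H\le T$. Put $\theta=e^{-100L}$. Then there is $H'$ with $T^\theta\le H'\le T$ and
$$\rho_T(HT)\le\rho_T(H'T)+O(L^{-1/3}).$$
The constants depend only on $G/\Gamma$ and $F$.
\end{thm}

We outline the proof. Given a piecewise nilsequence that correlates with $f$, we dilate it by primes much larger than $H$. A dilated nilsequence is defined only on multiples of the prime. Proposition \ref{ext} extends it to all integers without changing $G/\Gamma$ or $F$, and shows that averaged dilations and their extensions commute up to tiny errors. Lifting local phases in this way goes back to \cite{MRT2,MRTTZ} and was developed by Walsh \cite{W1,W2} and Pilatte \cite{P}. Here the lift is a linear operator, so polynomials in it can be used.

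The main difficulty is that an interval of length $H$ usually contains no multiple of such a large prime. As in \cite{MR}, we bring in a high power of an average over small primes. Lemma \ref{power} computes its norm by interpolating in the number of prime factors, with a polynomial of the kind used for approximate inclusion--exclusion \cite{KLS}. Its input, Lemma \ref{unif}, rests on the polynomial complexity of nilsequences proved by Huang, Xu and Ye \cite{HXY}. A form of Elliott's dual Tur\'an--Kubilius inequality \cite{El} then moves the correlation to the longer intervals. The jumps are so long that their errors are summable.

As a first application we obtain the conjecture, with a rate in the Fourier case.

\begin{thm}\label{four}
The Local Uniformity Conjecture holds. Moreover, for strongly aperiodic $f$ and $H\ge20$,
$$\limsup_{N\to\infty}\E_{n\le N}\sup_{\alpha\in[0,1]}\big|\E_{h\le H}f(n+h)e(h\alpha)\big|\ll(\log\log H)^{-1/3},$$
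with an absolute constant.
\end{thm}

In particular, the packing dimension hypotheses in \cite[Theorems 1.3 and 1.4]{HXY} can be dropped. Known reductions give the following consequences.

\begin{thm}\label{ell}
Let $f_1,\dots,f_k$ be multiplicative and bounded by $1$, with $f_1$ strongly aperiodic. Let $h_1,\dots,h_k\ge0$ be distinct integers.
\begin{enumerate}
\item $\displaystyle\lim_{H\to\infty}\limsup_{N\to\infty}\E_{a\le H}\Big|\E_{n\le N}\prod_jf_j(n+ah_j)\Big|=0$.
\item $\E^{\log}_{N/w\le n\le N}\prod_jf_j(n+h_j)\to0$ whenever $w\to\infty$ and $N\ge w$.
\item The logarithmic Sarnak conjecture holds.
\end{enumerate}
\end{thm}

For $k=2$, statement (2) is due to Tao \cite{Tao1}, and it was recently proved with ordinary averages in \cite{OA}. We do not obtain (2) with ordinary averages for $k\ge3$.

Section 2 contains the proof of Theorem \ref{comp}, and Section 3 the proofs of the other theorems. Proposition \ref{ext} is proved in Appendix A.

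\section{Proof of Theorem \ref{comp}}

In this section constants depend only on $G/\Gamma$ and $F$. Put $\Sigma=\sum_{p\le T}(1-|f(p)|)/p$. The theorem follows by iterating one jump.

\begin{prop}\label{jump}
Suppose that $L$ is sufficiently large, $\Sigma\le\log L$, and
$$100L\le\min(\log\log H,\ \log\log T-\log\log H).$$
Then there is $H'$ with $L\le\log\log H'-\log\log H\le3L$ and $\rho_T(HT)\le\rho_T(H'T)+O(L^{-1/3})$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{comp}]
By the standard upper bound for nonnegative multiplicative functions, $\sum_{n\le x}|f(n)|\ll xe^{-\Sigma}$ for $x\ge T$. If $\Sigma>\log L$, then $\rho_T(HT)\ll1/L$ and we may take $H'=T$.

Otherwise put $y_0=\log\log H$ and $y_*=\log\log T$. Given $y_j$, let $L_j=\min(y_j,y_*-y_j)/100$. If $L_j\ge L$, Proposition \ref{jump} produces $y_{j+1}\in[y_j+L_j,y_j+3L_j]$. While $y_j\le y_*/2$, the numbers $y_j$ grow geometrically. After that, $y_*-y_j$ decreases geometrically. Hence $\sum_jL_j^{-1/3}\ll L^{-1/3}$, and the process stops with $0\le y_*-y_j<100L$.
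\end{proof}

For the rest of the section we assume the hypotheses of Proposition \ref{jump} and put
$$\tau=1/\log H,\qquad\eta=e^{-\sqrt{\log H}},\qquad\ell=\lceil e^{7L}\rceil,\qquad J=100\ell .$$
Then $J\le(\log H)^{1/10}$. We write $\alpha\approx\beta$ if $|\alpha-\beta|\le e^{O(J)}\eta$, and $\alpha\lesssim\beta$ if $\alpha\le\beta+e^{O(J)}\eta$. Such errors are $O(\eta^{1/2})$.

\subsection{Dilations and their approximate adjoints}

We use the inner product $\ip uv=\sum_nu(n)\overline{v(n)}/n$ and its norm. The dilation $D_du(n)=u(dn)$ has adjoint $D_d^*u(n)=d1_{d|n}u(n/d)$.

An \emph{atom at $Y$} is a function that vanishes outside $(Y,eY]$ and equals $b_iF(g_i(n)\Gamma)$ on $I_i(Y)$, where $|b_i|\le1$ and $g_i\in\Poly(G)$. Its \emph{length} is $Y/T$. Thus $\rho_T(Y)$ is the supremum of $|\ip fv|$ over atoms at $Y$, and $D_d$ maps atoms at $Y$ to atoms at $Y/d$.

A \emph{combination} is a formal linear combination of atoms whose coefficients have absolute sum $e^{O(J)}$. It also defines a function on $\mathbb N$. Its length is the least length of its atoms.

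The \emph{packet} with index $a$ is the set of primes in $(e^{a\tau},e^{(a+1)\tau}]$, and $w_a$ is the sum of their reciprocals. We only use the three families $\mathcal A,\mathcal B,\mathcal C$ of indices for which $a\tau^2$ lies in
$$[e^{-2L},e^{-L}],\qquad[e^L,e^{2L}],\qquad[e^{3L},e^{4L}]$$
respectively. All primes involved lie between $P_0=\exp((\log H)^{0.9})$ and $T$. By the prime number theorem, $w_a\asymp1/a\ge(\log H)^{-3}$, and each family has total weight $\asymp L$. Averages over a packet use the weights $1/p$, and averages over a family use the weights $w_a$. Write $f(p)=\omega_p|f(p)|$ with $|\omega_p|=1$, and let
$$K_a=\E_p\,\overline{\omega_p}D_p ,$$
where $p$ runs over the packet $a$. These operators commute.

The following proposition is the algebraic input.

\begin{prop}\label{ext}
There is $C_0\ge1$ with the following property. Let $0<\epsilon<1/2$, $R\ge1$ and $Q\ge\epsilon^{-C_0}$, and let $I$ be an interval with $|I|\ge Q(R/\epsilon)^{C_0}$. Let $(q,\psi)$ be a random pair taking finitely many values, where $q\le R$ is $1$ or a prime and $\psi\in\Poly(G)$. Then all but at most $\epsilon Q$ primes $p\in[Q,2Q]$ have this property: for every $g\in\Poly(G)$ there is $\tilde g\in\Poly(G)$ with $\tilde g(n)\Gamma=g(n)\Gamma$ for $p\mid n$ such that, with probability at least $1-\epsilon$,
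\begin{equation}\label{good}
\sup_{I'\subset I}\Big|\sum_{n\in I',\ q|n}q(1-p1_{p|n})F(\tilde g(n)\Gamma)\overline{F(\psi(n)\Gamma)}\Big|\le\epsilon|I| .
\end{equation}
The supremum is over subintervals.
\end{prop}

Put $\kappa=1/(4C_0)$.

\begin{lem}\label{adj}
Let $K=K_a$, and let $v$ be an atom at $Y$ of length $N\ge H^{1/3}$. There is a convex combination $K^\dagger v$ of atoms at the points $pY$, with $p$ in the packet, such that
$$\ip{D_qK^\dagger v}{w}=\ip{D_qv}{Kw}+O(\eta)$$
for every atom $w$ and every $q\le N^\kappa$ that is $1$ or a prime.
\end{lem}

\begin{proof}
Consider the functions $\E_p\omega_pv_p$, where $v_p$ is an atom at $pY$ with $D_pv_p=v$. They lie in a bounded subset of a finite-dimensional space. By the minimax theorem it suffices to prove the following. For a random test $(q,w)$ taking finitely many values, the $v_p$ can be chosen so that
\begin{equation}\label{minimax}
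\E_{q,w}\E_p\big|\ip{D_qv_p}w-\ip{D_{pq}v_p}{D_pw}\big|\ll\eta .
\end{equation}
Indeed, $\E_p\omega_p\ip{D_{pq}v_p}{D_pw}=\ip{D_qv}{Kw}$.

The cell $I_i(pY)$ lies in $W_u=(e^{u/T},e^{(u+2)/T}]$ for $u=\lfloor T\log(pY)\rfloor+i$. As $p$ and $i$ vary, $O(T)$ values of $u$ occur. Each $W_u$ meets at most three cells of the atom $w(\cdot/q)$. Let $\psi$ be the polynomial sequence of one of them, chosen at random (or the identity if there is none). Apply Proposition \ref{ext} to $W_u$ with $\epsilon=\eta^2$, $R=N^\kappa$ and $Q=e^{a\tau}$. Define $v_p$ on $I_i(pY)$ by the resulting extension of $g_i(\cdot/p)$, or by $g_i(\cdot/p)$ itself if $p$ is exceptional for $W_u$.

By \eqref{good} and partial summation, $W_u$ contributes $O(\eta/T)$ to \eqref{minimax} outside the exceptional events. It contributes $O(1/T)$ in all cases. The exceptional events, including $p=q$, have probability $O(\eta^2/w_a)=O(\eta)$.
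\end{proof}

We fix such a choice for each atom and extend $K^\dagger$ linearly to combinations.

\begin{lem}\label{unif}
Let $d$ be a product of independent random primes: at most $J$ from packets in $\mathcal A$, or at most two from arbitrary packets. If $x,y$ are combinations of length at least $H^{1/3}$, then $\E\ip{D_dx}{D_dy}\approx\ip xy$.
\end{lem}

\begin{proof}
We may assume that $x,y$ are atoms with overlapping supports, and prove the bound $O(\eta)$. The left side is $\ip{\nu x}y$, where $\nu(n)=\E\,d1_{d|n}$. Put $N=\lceil\eta^{-5}\rceil$. Let $\mathcal F$ be the set of sequences
$$h\mapsto1_I(h)F(g(h)\Gamma)\overline{F(g'(h)\Gamma)}\qquad(1\le h\le N),$$
where $I$ is an interval and $g,g'\in\Poly(G)$. On every window of length $N$, the product $x\bar y$ is a bounded linear combination of three members of $\mathcal F$. So it suffices to show that
\begin{equation}\label{net}
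\E_n\sup_{\phi\in\mathcal F}\big|\E_{h\le N}(\nu(n+h)-1)\phi(h)\big|\ll\eta ,
\end{equation}
where $n$ runs over an interval of length at least $T$.

Modulo $\Gamma$, the Taylor coefficients of $g$ may be taken in a fixed compact set, and $g(h)$ depends on them with Lipschitz constant $N^{O(1)}$. As in the proof of \cite[Proposition 2.5]{HXY}, $\mathcal F$ therefore has a uniform $\eta$-net of size $N^{C_1}$, for an integer $C_1=O(1)$. Put $t=2C_1$. We estimate
$$\E_n\prod_{i=1}^{2t}(\nu(n+h_i)-1)=\E_{d_1,\dots,d_{2t}}\E_n\prod_{i=1}^{2t}(d_i1_{d_i|n+h_i}-1),$$
where the $d_i$ are independent copies of $d$. Since $d\le H^{e^{7L}}\le T^{1/(8t)}$, we may take $n$ uniform modulo $\prod d_i$, with error $O(T^{-1/2})$.

For any set $E$ of indices, $\E_n\prod_{i\in E}d_i1_{d_i|n+h_i}\le\prod_Ed_i/\mathrm{lcm}_E(d_i)$. Expose the primes one at a time. An earlier prime $p$ is repeated with probability at most $(\log H)^3/p$, and a repetition multiplies this ratio by at most $p$. So the ratio has expectation at most
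$$(1+2tJ(\log H)^3)^{2tJ}\le\Delta:=\exp((\log H)^{1/5}).$$

Now suppose that $h_1$ differs from all the other $h_i$. Expand the factors with $i\ge2$. The term indexed by $E$ vanishes if $d_1$ is coprime to $\prod_Ed_i$. Otherwise it equals $-\E_n\prod_Ed_i1_{d_i|n+h_i}$, because all the primes exceed $N$. Given the other $d_i$, the second case has probability at most $P_0^{-1/2}$. So the whole expectation is $O(\Delta P_0^{-1/2})$.

Only $O(N^t)$ tuples have no such isolated entry. Hence the $2t$-th moment of the inner average in \eqref{net} is $O(\Delta N^{-t}+\Delta P_0^{-1/2})$ for each $\phi$. Summing over the net gives $O(\Delta N^{-t/2})=O(\eta^{2t})$, and \eqref{net} follows.
\end{proof}

\subsection{Words in the operators}

Consider words in the letters $K_a$ and $K_a^\dagger$. A word is \emph{admissible} for $x$ if two conditions hold when it is applied to $x$. Every letter acts on a combination of length at least $H^{1/2}$. Every letter $K_a$ acts on a combination of length at least $p^{1/\kappa}$, for all $p$ in its packet. A word with $O(J)$ letters moves the position of an atom by a factor determined up to $e^{O(J\tau)}=1+o(1)$.

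\begin{lem}\label{words}
Let $x,y$ be combinations.
\begin{enumerate}
\item If $x$ has length at least $H^{1/3}$, then $\ip{K^\dagger x}y\approx\ip x{Ky}$.
\item If $W,W'$ are admissible for $x$ and consist of the same $O(J)$ letters, then $\ip{Wx}y\approx\ip{W'x}y$.
\item If $K$ is admissible for $x$, then $\|K^\dagger x\|^2\approx\|Kx\|^2\lesssim\|x\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Lemma \ref{adj} with $q=1$. If $K'$ is admissible for $x$, averaging that lemma over the primes $q$ of $K'$ gives
\begin{equation}\label{comm}
\ip{K'K^\dagger x}y\approx\ip{K'x}{Ky}\approx\ip{K^\dagger K'x}y .
\end{equation}
This gives the first relation in (3). The second follows from $\|Kx\|^2\le\E_p\|D_px\|^2$ and Lemma \ref{unif}.

For (2), write $x\equiv x'$ if $\ip{x-x'}w\approx0$ for all atoms $w$. By (1), $K^\dagger K'^\dagger x\equiv K'^\dagger K^\dagger x$. Also by (1), the relation $\equiv$ survives the application of a further admissible letter, since that letter can be moved onto $w$. (Atoms $w$ of length below $H^{1/3}$ have supports disjoint from the functions concerned.) Using \eqref{comm}, move all the daggered letters to the right. This only increases the lengths on which letters act. Then reorder the daggered letters among themselves, and the others among themselves. There are $O(J^3)$ operations in all, and their errors add.
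\end{proof}

Let $A=K_a$ with $a\in\mathcal A$, and put $P=e^{a\tau}$ and $S=A^\dagger A$.

\begin{lem}\label{pos}
Let $x$ be a combination of length at least $H/2$. Let $\varphi$ be a real polynomial of degree $O(J)$ with $|\varphi|\le m\le e^{O(J)}$ on $[0,1]$. Then $|\ip{\varphi(S)x}x|\lesssim m\|x\|^2$.
\end{lem}

\begin{proof}
By the Markov--Luk\'acs theorem, each of $m\pm\varphi$ is a sum of at most four polynomials of the form $zr(z)^2$ or $(1-z)r(z)^2$. Each $r$ has degree $O(J)$ and is $e^{O(J)}$ on $[1/3,2/3]$, so its coefficients are $e^{O(J)}$. Put $y=r(S)x$. By Lemma \ref{words}(1), the corresponding quadratic form is $\approx\|Ay\|^2$ or $\approx\|y\|^2-\|Ay\|^2$. Both are $\gtrsim0$ by Lemma \ref{words}(3).
\end{proof}

In the next lemma $A^Jx$ may have length far below $1$, so Lemma \ref{words} does not apply to it.

\begin{lem}\label{power}
If $x$ is a combination of length at least $HP^{J-\ell}$, then
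$$\big|\|A^Jx\|^2-\ip{S^Jx}x\big|\lesssim2\cdot2^{-39\ell}\|x\|^2 .$$
\end{lem}

\begin{proof}
Let $r_1,\dots,r_J$ be independent random primes from the packet of $A$. For each $m$, consider the random variable $Z=\overline{\omega_{r_1}\cdots\omega_{r_J}}\,x(r_1\cdots r_Jm)$ and its Hoeffding decomposition $Z=\sum_{E\subset[1,J]}Z_E$. Put $a_k=\sum_m\E|Z_E|^2/m$, where $|E|=k$. Conditioning on $r_1,\dots,r_j$ gives
$$t_j:=\E\|D_{r_1\cdots r_j}A^{J-j}x\|^2=\sum_k\binom jka_k .$$
We have $t_0=\|A^Jx\|^2$. For $j\ge\ell$, Lemmas \ref{unif} and \ref{words} give
\begin{equation}\label{tj}
t_j\approx\|A^{J-j}x\|^2\approx\ip{S^{J-j}x}x .
\end{equation}

Let $U$ be the set of integers in $(50\ell,51\ell]$, and let $\pi(k)=\prod_{i\in[1,J]\setminus U}(1-k/i)$. Then $\pi(0)=1$, and $\pi$ vanishes on $[1,J]\setminus U$. For $k\in U$,
$$|\pi(k)|=\binom Jk^{-1}\prod_{i\in U\setminus\{k\}}\frac i{|i-k|}\le2^{-49\ell}\frac{(2J)^{\ell-1}}{(\ell-1)!}\le2^{-49\ell}(200e)^\ell\le2^{-39\ell}.$$
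Note that $\binom jk/\binom Jk=\binom{J-k}{J-j}/\binom Jj$. Since $\deg\pi=J-\ell$, Newton's interpolation formula yields $\gamma_\ell,\dots,\gamma_J$ with $|\gamma_j|\le4^J$ and
$$\sum_{j\ge\ell}\gamma_j\binom jk=\pi(k)\binom Jk\qquad(0\le k\le J).$$
As $a_k\ge0$, we conclude that $|\sum_j\gamma_jt_j-t_0|\le2^{-39\ell}t_J$. The same computation with $a_k=z^{J-k}(1-z)^k$ gives $|\sum_j\gamma_jz^{J-j}-z^J|\le2^{-39\ell}$ on $[0,1]$. Now use \eqref{tj} and Lemma \ref{pos}.
\end{proof}

\subsection{The use of multiplicativity}

We have $|f(pn)-\omega_pf(n)|\le1-|f(p)|+2\cdot1_{p|n}$. So on any interval $[Z,20Z]$, the function $D_pf-\omega_pf$ has norm $O(1-|f(p)|+p^{-1/2})$. The mean square of this bound over a family is $O((1+\Sigma)/L)=O(L^{-2/3})$. In particular,
\begin{equation}\label{mult}
\E_a|\ip f{K_a^*x_a-x_a}|\ll L^{-1/3}
\end{equation}
whenever each $x_a$ is supported in an interval of this form and $\|x_a\|\ll1$.

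\begin{lem}\label{TK}
Let $a$ run over one family. Let $x_a$ be combinations of length at least $H^{1/3}$, all supported in one interval $[Z,20Z]$, with $\|x_a\|\ll1$. Then $\E_a\ip f{K_ax_a-x_a}\ll L^{-1/3}$.
\end{lem}

\begin{proof}
Put $\nu_a(n)=\E_pp1_{p|n}$. By Lemma \ref{unif}, $\E_p\|D_px_a\|^2\ll1$. By Cauchy--Schwarz, we may thus replace $\ip f{K_ax_a}=\E_p\ip{\omega_pf}{D_px_a}$ by $\E_p\ip{D_pf}{D_px_a}=\ip f{\nu_ax_a}$, with average error $O(L^{-1/3})$.

For $a\ne a'$, Lemma \ref{unif} gives $\ip{(\nu_a-1)x_a}{(\nu_{a'}-1)x_{a'}}\approx0$. Since $\nu_a^2\le\E_{p,p'}pp'1_{pp'|n}+\nu_a/w_a$, it also gives $\|(\nu_a-1)x_a\|^2\ll1/w_a$. Hence $\|\E_a(\nu_a-1)x_a\|^2\ll1/L$.
\end{proof}

For distinct primes $D_pD_q^*=D_q^*D_p$, while $\|D_p^*v\|^2=p\|v\|^2$. Expanding the square therefore gives, for finitely supported $v_a,u_a$ and $\beta_a\ge0$,
\begin{equation}\label{bessel}
\Big\|\sum_a\beta_a(K_a^*v_a-u_a)\Big\|^2\le\sum_a\frac{\beta_a^2}{w_a}\|v_a\|^2+\sum_{a,a'}\beta_a\beta_{a'}|\Lambda_{a,a'}| ,
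\end{equation}
where
$$\Lambda_{a,a'}=\ip{K_{a'}v_a}{K_av_{a'}}-\ip{v_a}{K_au_{a'}}-\ip{K_{a'}u_a}{v_{a'}}+\ip{u_a}{u_{a'}} .$$

\subsection{Proof of Proposition \ref{jump}}

Let $v$ be an atom at $HT$. We write $B_b=K_b$ for $b\in\mathcal B$, $C_c=K_c$ for $c\in\mathcal C$, and $S_a=K_a^\dagger K_a$ for $a\in\mathcal A$. We will show that
\begin{equation}\label{goal}
\E_b\ip f{B_b^\dagger v}=\ip fv+O(L^{-1/3}).
\end{equation}
This proves the proposition, because $B_b^\dagger v$ is a convex combination of atoms at points $pHT$, and $H'=pH$ is in the required range.

Let
$$\varphi(z)=\sum_{i\ge J}\binom{J+\ell}iz^i(1-z)^{J+\ell-i}=z^J\varphi_0(z),\qquad1-\varphi(z)=(1-z)\varphi_1(z).$$
Thus $\varphi(z)$ is the probability of at least $J$ successes in $J+\ell$ trials. The union bound and Markov's inequality give, on $[0,1]$,
\begin{equation}\label{phi}
0\le\varphi\le1,\qquad z^J\varphi_0^2\le\varphi_0\le\binom{J+\ell}\ell\le2^{9\ell},\qquad0\le\varphi_1\le101 .
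\end{equation}

\medskip
\noindent{\bf Step 1.} {\em If $x=v$ or $x=B_b^\dagger v$, then $\E_{a\in\mathcal A}\ip f{x-\varphi(S_a)x}\ll L^{-1/3}$.}

Put $x_a=\varphi_1(S_a)x$, so that $x-\varphi(S_a)x=x_a-S_ax_a$. Lemma \ref{pos} gives $\|x_a\|\ll1$. Apply \eqref{bessel} with $v_a=K_ax_a$, $u_a=S_ax_a$ and $\beta_a=w_a$. By Lemma \ref{words}(1) and \eqref{comm}, $\Lambda_{a,a'}\approx0$. Hence $\|\E_a(K_a^*v_a-u_a)\|^2\ll1/L$. All these functions are supported in one interval $[Z,20Z]$. So, with errors $O(L^{-1/3})$,
$$\E_a\ip f{S_ax_a}=\E_a\ip f{K_a^*K_ax_a}=\E_a\ip f{K_ax_a}=\E_a\ip f{x_a},$$
where we used \eqref{mult} and Lemma \ref{TK}.

\medskip
\noindent{\bf Step 2.} {\em Inner products after dilation by large primes.}

Fix $a\in\mathcal A$, with $A,P,S$ as before, and put $h=(A^\dagger)^J\varphi_0(S)v$. By Lemmas \ref{words} and \ref{pos} and \eqref{phi},
$$\|h\|^2\approx\ip{S^J\varphi_0(S)^2v}v\ll2^{9\ell},\qquad\|S^{J/2}h\|^2\approx\ip{\varphi(S)^2v}v\ll1 .$$
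For a word $W$ with at most three letters of the form $B_b$, $B_b^\dagger$ or $C_c$, put $[W]=A^JWh$.

The length of $h$ is $(1+o(1))HP^J$. We have $P^\ell\ge H^{e^{5L}}$, whereas the primes in $\mathcal B$ and $\mathcal C$ are at most $2H^{e^{4L}}$. So $Wh$ has length at least $HP^{J-\ell}$. Moreover, any word made of powers of $S$ and at most six letters from $\mathcal B$ and $\mathcal C$, daggered or not, is admissible for $h$. In particular $\|Wh\|^2\ll2^{9\ell}$. Lemma \ref{power} and polarization give
\begin{equation}\label{gram}
\ip{[W]}{[W']}=\ip{S^JWh}{W'h}+O(2^{-30\ell}).
\end{equation}
Since $\ip{S^JWh}{Wh}\approx\|WS^{J/2}h\|^2$, it follows that $\|[W]\|\ll1$.

Undaggered operators commute exactly, so $B_b[W]=[B_bW]$ and $C_c[W]=[C_cW]$. Finally, Lemma \ref{words}(2) gives
\begin{equation}\label{ident}
\|[1]-\varphi(S)v\|^2\approx0,\qquad\|[B_b^\dagger]-\varphi(S)B_b^\dagger v\|^2\approx0 .
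\end{equation}

\medskip
\noindent{\bf Step 3.} {\em For each $a\in\mathcal A$, $\E_b\ip f{[B_b^\dagger]}=\ip f{[1]}+O(L^{-1/3})$.}

The combinations $[1]$ and $[B_b^\dagger]$ have length at least $H/2$. Lemma \ref{TK} for the family $\mathcal C$ gives
\begin{equation}\label{down}
\E_c\ip f{[C_cW]}=\ip f{[W]}+O(L^{-1/3})\qquad(W=1\text{ or }B_b^\dagger).
\end{equation}
By \eqref{mult}, $\E_b\ip f{B_b^*[C_c]}=\ip f{[C_c]}+O(L^{-1/3})$ for each $c$. So it remains to show that
\begin{equation}\label{last}
\E_{b,c}\ip f{B_b^*[C_c]-[C_cB_b^\dagger]}\ll L^{-1/3}.
\end{equation}

Group the terms according to $n=c-b$. Then $n\asymp c$, so $w_c\asymp1/n$, and the sum of $1/n$ over all values of $n$ is $O(L)$. The functions in one group are supported in a common interval $[Z,20Z]$. Apply \eqref{bessel} to one group, with
$$v_b=[C_{b+n}],\qquad u_b=[C_{b+n}B_b^\dagger],\qquad\beta_b=w_bw_{b+n}.$$
By \eqref{gram} and Lemma \ref{words}, each of the four terms of $\Lambda_{b,b'}$ equals
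$$\ip{S^JB_{b'}B_b^\dagger C_{b+n}C_{b'+n}^\dagger h}h+O(2^{-30\ell}).$$
Hence $\Lambda_{b,b'}\ll2^{-30\ell}$, and the group has norm $O(L^{1/2}/n)$. Summing over $n$ and dividing by the total weight, which is $\asymp L^2$, bounds the left side of \eqref{last} by $O(L^{-1/2})$.

\medskip
Average Step 3 over $a$, and use \eqref{ident} and Step 1. This gives \eqref{goal} and proves Proposition \ref{jump}. \qed

\section{Proofs of Theorems \ref{main}, \ref{four} and \ref{ell}}

We use the inverse theorem for the Gowers norms \cite{GTZ} and its converse \cite[Appendix G]{GTZ4}. We also use \cite[Theorem 1.5]{MRTTZ}, which states the following. If $0<\theta<1/2$, $X^\theta\le H\le X^{1-\theta}$ and $\mathcal U_s(f;X,H)\ge\delta$, then $M(f;C(X/H)^{s+1},Q)\ll1$ for some $C,Q\ll1$, with constants depending on $s,\delta,\theta$.

\begin{lem}\label{long}
Given $G/\Gamma$, $F$ and $\theta,\delta>0$, there is $C$ such that the following holds. If $T\ge C$, $T^\theta\le H'\le T$ and $\rho_T(H'T)\ge\delta$, then $M(f;CT^{s+1},C)\le C$.
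\end{lem}

\begin{proof}
On a proportion $\gg\delta$ of the cells, $f$ has correlation $\gg\delta$ with some $F(g(n)\Gamma)$. Let $H''$ be a small multiple of $\delta H'$. In each such cell, the correlation persists on a proportion $\gg\delta$ of the intervals $[x,x+H'']$. By the converse to the inverse theorem, $\mathcal U_s(f;Y,H'')\gg1$ for some $Y\asymp H'T$. Since $Y^{\theta/3}\le H''\le Y^{1/2}$ and $Y/H''\asymp T$, the quoted theorem applies. Enlarging the second argument of $M$ by a bounded factor increases $M^2$ by at most $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the inverse theorem and the pigeonhole principle there are $c>0$ and a pair $G/\Gamma$, $F$, taken from a finite list depending on $s$ and $\delta$, such that
$$\frac1X\int_X^{2X}\sup_g\big|\E_{x\le n\le x+H}f(n)\overline{F(g(n)\Gamma)}\big|\,dx\ge c .$$
Take $T=\lceil100X/(cH)\rceil$. Each interval $[x,x+H]$ is a union of cells $I_i(X)$ and two pieces of total length at most $cH/10$. Hence $\rho_T(X)\gg c$, while $X/T\asymp cH$ and $X/T\le T$.

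Choose $L$ so that the error in Theorem \ref{comp} is less than half of this lower bound. If $H$ is large enough, that theorem gives $\rho_T(H'T)\gg c$ with $T^\theta\le H'\le T$. Lemma \ref{long} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
The first assertion is immediate from Theorem \ref{main}. For the second we may assume that $H$ is large. Take $G/\Gamma=\mathbb R/\Z$, $F(x)=e(x)$ and $T=\lceil X/\sqrt H\rceil$. The average over $X<n\le2X$ is $O(\rho_T(X)+H^{-1/2})$. Apply Theorem \ref{comp} with $L=(\log\log H)/200$. For fixed $H$, Lemma \ref{long} shows that $\rho_T(H'T)\to0$ as $X\to\infty$. Now sum over dyadic ranges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ell}]
The linear forms $a$ and $n+ah_j$ are pairwise independent. By the generalized von Neumann inequality, $\E_{a\le H}|\E_{n\le N}\prod_jf_j(n+ah_j)|$ is small when the average of $\|f_1\|_{U^{k+1}[x,x+O(H)]}$ over $x\le N$ is small. So (1) follows from Theorem \ref{four}. The same argument works for logarithmic averages over $[N/w,N]$.

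Suppose that (2) fails. Pass to a sequence of pairs $(N,w)$ along which all the limits
$$c(a)=\lim\E^{\log}_{N/w\le n\le N}\prod_jf_j(n+ah_j)$$
exist and $c(1)\ne0$. Then $\sum_p(1-|f_j(p)|)/p<\infty$ for each $j$, since otherwise $|f_j|$ has mean zero. The entropy decrement theorem of Tao and Ter\"av\"ainen \cite[Theorem 3.6]{TT} states that, for each $\epsilon>0$,
$$\E_{2^r\le p<2^{r+1}}\Big|c(p)-c(1)\prod_jf_j(p)\Big|\le\epsilon$$
for all $r$ outside a set with finite sum of reciprocals. Hence $\E_{2^r\le p<2^{r+1}}|c(p)|\ge|c(1)|/2$ for infinitely many $r$.

On the other hand, $\E_{a\le H}|c(a)|^2\to0$ by the first paragraph. By the correspondence principle, $|c(a)|^2$ is a multiple correlation sequence. For such sequences, the Gowers uniformity of the primes gives \cite{FHK}
$$\limsup_{P\to\infty}\E_{p\le P}|c(p)|^2\le\max_{(r,W)=1}\limsup_{H\to\infty}\E_{a\le H}|c(Wa+r)|^2+o_{z\to\infty}(1),$$
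where $W=\prod_{p\le z}p$. The first term on the right is zero, a contradiction.

Finally, Theorem \ref{four} for $\mu$ and the converse to the inverse theorem give \cite[Conjecture 2.1]{HXY}. By \cite{Tao2}, this is equivalent to (3).
\end{proof}

\appendix
\section{Proof of Proposition \ref{ext}}

We take counterexamples with $C_0\to\infty$ and pass to an ultraproduct. A quantity is \emph{moderate} if it is $O(\epsilon^{-A})$ for some standard $A$, and \emph{negligible} if it is $O(\epsilon^A)$ for all standard $A$. Thus $1/Q$ is negligible, and a prime $p\in[Q,2Q]$ divides no moderate positive integer. All moduli $d$ below are at most $2QR^{O(1)}$, so $d/|I|$ is negligible. The letters $k$ and $M$ denote moderate positive integers.

We allow $G$ to be replaced by a fixed power of itself. Polynomial sequences have the form $g(t)=\exp(\sum_ig_it^i)$ with $g_i\in\mathfrak g_i$. A \emph{subgroup} $H$ is given by subspaces $\h_0=\h_1\supset\h_2\supset\cdots$ with $\h_i\subset\mathfrak g_i$ and $[\h_i,\h_j]\subset\h_{i+j}$, spanned by rational vectors of moderate height. Put $\dim H=\sum_{i\ge1}\dim\h_i$.

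Let $\mathcal E$ be the set of $\sigma\in\Poly(G)$ such that $\log\sigma$ is moderate on $I$. Equivalently, its $i$-th Taylor coefficient at any point of $I$ is $O(M|I|^{-i})$. Let $\mathcal R_d$ be the set of $\gamma\in\Poly(G)$ such that the coefficients of $\log\gamma(dt)$ are rational with a moderate common denominator. Both are groups by the Baker--Campbell--Hausdorff formula. A \emph{$d$-factorization} of $g$ is an identity
$$g=\sigma h\gamma,\qquad\sigma\in\mathcal E,\quad h\in\Poly(H),\quad\gamma\in\mathcal R_d .$$

An \emph{$i$-character} of $H$, for $i\ge1$, is a nonzero rational linear form $\xi$ on $\h_i$, of moderate height, that vanishes on $\h_{i+1}$ and on $[\h_j,\h_{i-j}]$ for $0<j<i$. The map $h\mapsto\xi(h):=\xi(h_i)$ is a homomorphism on $\Poly(H)$, and it is unchanged by translations of $t$. The factorization is \emph{$d$-irrational} if no character satisfies
\begin{equation}\label{major}
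\xi(h)=\frac b{kd^i}+O(M|I|^{-i}),\qquad b\in\Z .
\end{equation}
These notions follow Green and Tao \cite{GT}.

Suppose that \eqref{major} holds. Choose $X\in\h_i$ of moderate height with $\xi(X)=1$, and $n_0\in I$. Multiply $h$ on the right by $\exp(-bt^iX/(kd^i))$, and on the left by a suitable $\exp(\beta(t-n_0)^iX)\in\mathcal E$. This makes $\xi(h)=0$, so $\h_i$ may be replaced by $\ker\xi$. (If $i=1$, first remove the constant term by writing it as a moderate element of $H$ times an element of $H\cap\Gamma$.) Thus every $d$-factorization can be refined, using factors in $\Poly(H)$, to a $d$-irrational one.

\begin{lem}\label{compare}
Let $g=\sigma h\gamma=\sigma'h'\gamma'$ be $d$-factorizations with subgroups $H,H'$, the first being $d$-irrational. There is a rational $\lambda\in G$ of moderate height such that, after replacing $(\sigma',h',\gamma',H')$ by $(\sigma'\lambda^{-1},\lambda h'\lambda^{-1},\lambda\gamma',\lambda H'\lambda^{-1})$, we have $\h_i\subset\h_i'$ for all $i$ and $\gamma'\gamma^{-1}\in\Poly(H')$.
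\end{lem}

\begin{proof}
Choose $n_0\in I\cap d\Z$ and expand everything in powers of $t-n_0$. Write $h(n_0)$ as a moderate element of $H$ times an element of $H\cap\Gamma$, and move these into $\sigma$ and $\gamma$. Do the same for $h'$. This does not affect the conclusion, and now $h(n_0)=h'(n_0)=1$. The element $\lambda=\gamma(n_0)\gamma'(n_0)^{-1}=\sigma(n_0)^{-1}\sigma'(n_0)$ has moderate size and denominator. After conjugating, $h=\alpha h'\beta$ with $\alpha\in\mathcal E$ and $\beta=\gamma'\gamma^{-1}\in\mathcal R_d$, and all four sequences equal $1$ at $n_0$.

Suppose that $\log\alpha$ and $\log\beta$ have no terms of degree below $i$. Then $\alpha_i+\beta_i=h_i-h_i'\in\h_i+\h_i'$. Take an integral linear form of moderate height vanishing on $\h_i+\h_i'$. Its value at $\alpha_i$ is $O(M|I|^{-i})$ and its value at $\beta_i$ lies in $(kd^i)^{-1}\Z$, so both values are zero. Hence $\alpha_i,\beta_i\in\h_i+\h_i'$. Split each into its two components, with the same bounds, and absorb these into $h$ and $h'$.

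After $s$ steps we have $\alpha=\alpha^{(1)}\alpha^{(2)}$ and $\beta=\beta^{(2)}\beta^{(1)}$. The factors lie in $\mathcal E$ and $\mathcal R_d$ respectively, those marked $(1)$ lie in $\Poly(H)$, and those marked $(2)$ lie in $\Poly(H')$. So $(\alpha^{(1)})^{-1}h(\beta^{(1)})^{-1}$ has its $i$-th coefficient in $\mathfrak k_i=\h_i\cap\h_i'$. By irrationality, no $i$-character of $H$ vanishes on $\mathfrak k_i$. That is,
$$\h_i=\mathfrak k_i+\h_{i+1}+\sum_{0<j<i}[\h_j,\h_{i-j}] .$$
Upward induction gives $\h_i=\mathfrak k_i+\h_{i+1}$, and downward induction gives $\h_i=\mathfrak k_i$. Then $\beta\in\Poly(H')$.
\end{proof}

We may therefore define $\dim_dg$ as $\dim H$ for any $d$-irrational factorization. It is the least dimension of a $d$-factorization, and it cannot increase when $d$ is replaced by a multiple.

A coordinate projection $\pi$ of an irrational factorization is irrational in $\pi H$, because characters pull back. So, for a tuple $\Psi$ of polynomial sequences,
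$$\dim_d(g\mid\Psi):=\dim_d(g,\Psi)-\dim_d\Psi=\sum_{i\ge1}\dim(\h_i\cap\ker\pi)\in[0,s\dim G],$$
where $H$ belongs to $(g,\Psi)$ and $\pi$ forgets $g$. By Lemma \ref{compare}, this number cannot increase when $\Psi$ is enlarged or $d$ is replaced by a multiple.

For a prime $p\in[Q,2Q]$ with $p\nmid d$, call $g$ \emph{$(d,p)$-regular} if $\dim_{pd}g=\dim_dg$. Equivalently, its $d$-irrational factorizations are $pd$-irrational. Regularity passes to subtuples. An \emph{extension} of $g$ is a sequence $g\gamma$ with $\gamma\in\Poly(G)$ and $\gamma(p\Z)\subset\Gamma$. Such a $\gamma$ lies in $\mathcal R_p$, so passing to an extension does not change $\dim_{pd}$.

\begin{lem}\label{reg}
Let $d\mid D$, where $D$ is a product of boundedly many primes, each at most $R$.
\begin{enumerate}
\item Given $\Psi$, every internal set of primes in $[Q,2Q]$ with at least $Q/M$ elements contains a prime $p$ for which $\Psi$ is $(D,p)$-regular.
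\item If $g$ is $(D,p)$-regular, then it is $(d,p)$-regular.
\item If $g$ is $(d,p)$-regular, $\Phi$ is a fixed Lipschitz function and $I'\subset I$ is an interval, then $|I|^{-1}\sum_{n\in I',\,d|n}d(1-p1_{p|n})\Phi(g(n)\Gamma)$ is negligible.
\item If $\Psi$ is $(d,p)$-regular, then every $g$ has an extension $\tilde g$ with $\dim_d(\tilde g,\Psi)=\dim_{pd}(g,\Psi)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Discard the $O(1)$ primes dividing $D$, and fix a $D$-irrational factorization of $\Psi$. If (1) fails, then each remaining prime has a character satisfying \eqref{major} with modulus $pD$. By saturation the moderate parameters can be bounded uniformly in $p$. By pigeonholing, there are fixed $\xi,i,k$ such that
$$\|kD^i\xi(h)p^i\|_{\mathbb R/\Z}\le M(QD/|I|)^i$$
for at least $Q/M$ integers $p\le2Q$, after enlarging $M$. The right side is negligible. By the lemma on strongly recurrent polynomials \cite[Lemma 4.5]{GT}, $\|k'D^i\xi(h)\|_{\mathbb R/\Z}\le M'(D/|I|)^i$ for some moderate $k',M'$. This contradicts $D$-irrationality.

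(2) Let $g=\sigma h\gamma$ be $d$-irrational in $H$, and suppose that $\xi(h)=b/(k(pd)^i)+O(M|I|^{-i})$. Then $p^i\nmid b$. Refine to a $D$-irrational factorization with middle term $h'\in\Poly(H')$. Then $\xi(h')=\beta+O(M'|I|^{-i})$, where $\beta\in(k'(pD)^i)^{-1}\Z$ has denominator divisible by $p$. So $\beta\ne0$, and hence $\xi(h')\ne0$. Thus $\xi$ restricts to a character of $H'$, and this contradicts $(D,p)$-regularity.

(3) Take a $d$-factorization that is $pd$-irrational. On $d\Z$, the sequence $\gamma(n)\Gamma$ has period $dk$ and takes values $\gamma_0\Gamma$ with $\gamma_0$ of moderate height. Given a standard $A$, split $I'\cap d\Z$ into moderately many progressions of step $dk$, on each of which $\sigma$ is constant up to $\epsilon^A$. Progressions of negligible relative length may be ignored. On each of the others, $\Phi(g(n)\Gamma)$ is, up to $O(\epsilon^A)$, a function of moderate Lipschitz norm evaluated at the image of $h(n)$ in $H/(H\cap\gamma_0\Gamma\gamma_0^{-1})$.

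We claim that $h$ is equidistributed there, with negligible error, both along the progression and along its multiples of $p$. Otherwise the quantitative Leibman theorem \cite[Theorem 2.9]{GT} gives a nontrivial horizontal character $\xi$ of moderate size such that $\xi\circ h$ has moderate smoothness norm along one of the two progressions. Let $i$ be maximal with $\xi|_{\h_i}\ne0$. The leading coefficient of $\xi\circ h$ then gives \eqref{major} with modulus $pd$, a contradiction. The claim implies (3).

(4) Let $(g,\Psi)=\sigma h\gamma$ be a $pd$-irrational factorization with subgroup $H$, and let $\pi$ forget $g$. Let $\Psi=\sigma_0h_0\gamma_0$ be a $d$-factorization that is $pd$-irrational. By Lemma \ref{compare} and equality of dimensions, we may assume that its subgroup is $\pi H$ and that $\gamma_0\pi(\gamma)^{-1}\in\Poly(\pi H)\cap\mathcal R_{pd}$. Lift this sequence, coefficient by coefficient, to $\beta\in\Poly(H)\cap\mathcal R_{pd}$. Replacing $(h,\gamma)$ by $(h\beta^{-1},\beta\gamma)$, we get $\gamma=(\gamma_1,\gamma_0)$ with $\gamma_0\in\mathcal R_d$.

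It remains to write $\gamma_1=\gamma'\gamma''$ with $\gamma'\in\mathcal R_d$ and $\gamma''(p\Z)\subset\Gamma$, for then $\tilde g=g(\gamma'')^{-1}$ works. This is a B\'ezout argument as in \cite{MRTTZ}. Move the constant term of $\gamma_1$ to the left. Suppose that $\log\gamma_1$ begins with $Xt^i/(k(pd)^i)$, where $X\in\mathfrak g_i$ is integral. Fix an integer $m$ such that $\exp(mX')\in\Gamma$ for all integral $X'$, and write
$$\frac1{k(pd)^i}=\frac y{kd^i}+\frac{mz}{p^i},\qquad y,z\in\Z .$$
Remove $\exp(yXt^i/(kd^i))$ on the left and $\exp(mzXt^i/p^i)$ on the right, and proceed to degree $i+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ext}]
Suppose that more than $\epsilon Q$ primes are bad. For each of them fix a sequence $g$ such that every extension of $g$ fails \eqref{good} with probability greater than $\epsilon$.

For a finite list of tests $(q_j,\psi_j)$, put $d=\prod q_j$ and $\Psi=(\psi_j)$. The \emph{complexity} of a factorization is the least integer bounding all of its moderate parameters. For each of the boundedly many possible dimensions $m$, choose an extension $g_m$ for which $(g_m,\Psi)$ has a $d$-factorization of dimension at most $m$ with least possible complexity, moderate or not. (If there is none, take $g_m=g$.) These choices are internal. A \emph{continuation} of the list is obtained by appending, for each $m$, one test on which $g_m$ fails \eqref{good}.

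Start from the empty list and make $s\dim G+1$ successive continuations. The final list has bounded length. For each bad $p$, a list of independent tests is such a chain with probability at least $\epsilon^{O(1)}$. By Fubini's theorem, one list is a chain for at least $\epsilon^{O(1)}Q$ bad primes. By Lemma \ref{reg}(1), the final tuple is regular for one of these primes $p$. By Lemma \ref{reg}(2), so is the tuple at every earlier stage.

The integers $\dim_{pd}(g\mid\Psi)$ do not increase along the chain. So they agree at two consecutive stages $(d,\Psi)$ and $(d',\Psi')$; call their common value $r$. Put $m=\dim_{pd}(g,\Psi)$. By Lemma \ref{reg}(4) and the minimality of the complexity, $\dim_d(g_m,\Psi)\le m$. Since $\Psi$ is regular,
$$\dim_{d'}(g_m\mid\Psi')\le\dim_d(g_m\mid\Psi)\le r=\dim_{pd'}(g_m\mid\Psi').$$
Since $\Psi'$ is regular, it follows that $(g_m,\Psi')$ is $(d',p)$-regular. Let $(q,\psi)$ be the test appended for $g_m$. By Lemma \ref{reg}(2), the pair $(g_m,\psi)$ is $(q,p)$-regular. Lemma \ref{reg}(3) now shows that $g_m$ satisfies \eqref{good} for this test, a contradiction.
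\end{proof}

\end{document}
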